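\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\begin{document}
\title{Fractional parts of cubic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a number $\nu>1/4$ such that $\min_{1\le n\le N}\|\alpha n^3\|\ll N^{-\nu}$ for every real $\alpha$, and such that $\|f(n)\|<n^{-\nu}$ infinitely often for every cubic $f$ with irrational leading coefficient. This passes the exponent $1/4$ of Danicic (1957). The proof gives a power saving over Weyl's inequality for cubic sums, on average over a short range of multiples. For a single sum we save a factor $\exp(c\log N/\log\log N)$.
\end{abstract}

\maketitle

\section{Introduction}

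We ask for which $\nu$ the bound
\begin{equation}\label{eq:loc}
\min_{1\le n\le N}\|\alpha n^3\|\ll N^{-\nu}
\end{equation}
holds uniformly in real $\alpha$, and for which $\nu$ the inequality
\begin{equation}\label{eq:io}
\|f(n)\|<n^{-\nu}
\end{equation}
has infinitely many solutions in natural numbers whenever $f$ is a real cubic polynomial with irrational leading coefficient. Danicic \cite{dan} proved \eqref{eq:loc} for $\nu<1/4$, and Weyl's inequality gives \eqref{eq:io} in the same range.

\begin{thm}\label{thm1}
Let
\[
\nu=\frac14+\frac1{40000}.
\]
\begin{enumerate}
\item[(i)] The bound \eqref{eq:loc} holds for all real $\alpha$ and all $N\ge1$, with an absolute implied constant.
\item[(ii)] If $f$ is a real cubic polynomial with irrational leading coefficient, then \eqref{eq:io} has infinitely many solutions.
\end{enumerate}
\end{thm}

Theorem \ref{thm1} rests on a new bound for Weyl sums. Put
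\[
F(\alpha)=\sup_{I,\,g}\Bigl|\sum_{n\in I}e(\alpha n^3+g(n))\Bigr|,
\]
where $I$ runs over sets of at most $N$ consecutive integers and $g$ over real polynomials of degree at most $2$. Let $0<\eta\le1/4$ and $1\le H\le N$, and suppose that there are coprime integers $a_0,q$ with
\begin{equation}\label{eq:dio}
\Bigl|\alpha-\frac{a_0}q\Bigr|\le\frac1{q^2},\qquad N^{1+\eta}\le q\le HN^{2-\eta}.
\end{equation}
Weyl's method bounds the mean square of $F(h\alpha)$ over $h\le H$ by $N^{3/2+\e}$.

\begin{thm}\label{thm2}
If \eqref{eq:dio} holds and $N^\eta\le H\le N$, then
\[
\sum_{h\le H}F(h\alpha)^2\ll HN^{3/2-\eta^2/1200+\e}.
\]
\end{thm}

\begin{thm}\label{thm3}
If \eqref{eq:dio} holds with $H=1$, and $N\ge16$, then
\[
F(\alpha)\ll N^{3/4}\exp\Bigl(-\frac{\eta}{4000}\,\frac{\log N}{\log\log N}\Bigr).
\]
\end{thm}

We compare these statements with earlier work. Baker \cite{rcb1} extended Danicic's theorem to cubic polynomials without constant term. For squares, Zaharescu \cite{zah} passed the classical exponent $1/2$, and for large degrees the exponent $2^{1-k}$ has long been superseded. For cubes the record has remained $1/4$, as far as we know; see the accounts in \cite{rcb3} and \cite{hu}. The same barrier underlies the work on primes in \cite{rcb4}, where it appears as the number $J=4$ that limits the ranges of the cubic Type I and Type II sums.

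For a single sum, Vaughan \cite{vau1} sharpened Weyl's $N^{3/4+\e}$ to $N^{3/4}(\log N)^{1/4+\e}$ for monomials on minor arcs. Heath-Brown \cite{hb} obtained $N^{5/7+\e}$ for monomials with quadratic irrational $\alpha$, assuming the $abc$ conjecture. Kerr \cite{kerr} improved Weyl's bound for certain short sums with rational leading coefficient. By Roth's theorem, Theorem \ref{thm3} applies to every real algebraic irrational $\alpha$ for all large $N$. We do not obtain a power saving for a single sum, and we do not treat prime arguments. The numerical constants have not been optimized.

The method is as follows. One differencing leads to quadratic sums, typically of size $N^{1/2}$, and the exponent $3/4$ comes from estimating them separately. We restrict the shifts to multiples of a small number $m$, as in the $q$-analogue of van der Corput's method (compare \cite{hb}), and then average over $m$. The leading coefficients become $m\beta$, with $\beta=6\alpha hd$. We transform all these sums by Poisson summation, using a single fraction $a/c$ close to $\beta$. The sum attached to $m$ then depends only on the residue modulo $m$ of a rational number $b/c$, and on seven real parameters that need be known only roughly.

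If the average over $m$ shows no cancellation, then $b/c$ is biased modulo many primes. Young's large sieve for rationals \cite{young} shows that little more than $N$ of the roughly $N^2$ available rationals are so biased. The numbers $\beta$ spread over substantially more than $N$ intervals of length $N^{-2}$, and Theorem \ref{thm2} follows. When $H=1$ this just fails. We then use the divisors of a number with many prime factors to strengthen the bias until Gallagher's larger sieve \cite{gal} applies. That part of the argument is related in spirit to the preprint \cite{pc}, which combines Hecke averages with a determinant estimate to find the pair correlation of $\alpha n^2$. No result of \cite{pc} is used here.

It remains to fix notation. As usual $e(x)=e^{2\pi ix}$, $\|x\|$ is the distance from $x$ to the nearest integer, $\tau$ is the divisor function, and $\omega(n)$ counts the distinct prime factors of $n$. A bar over an integer denotes its inverse to the relevant modulus. We take $N$ large and write $\LL=\log N$. The number $\e>0$ is arbitrarily small and $A>0$ depends only on $\eta$; both may change from line to line. Implied constants depend at most on $\eta$ and $\e$.

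In Sections \ref{sec2}--\ref{sec4} we assume \eqref{eq:dio} and use parameters $V,Z,K$ with
\begin{equation}\label{eq:par}
N^{\eta/50}\le V\le N^{\eta/20},\qquad 1\le Z\le V^{1/10},\qquad \LL^2\le K\le V^{1/30}.
\end{equation}
Put
\[
M=ZV,\qquad Y=K^2,\qquad C=NM^{1/2},\qquad D=N\LL/M,
\]
so that $M\le N^{\eta/10}$ and $YM^{1/2}\le V$. Let $\mc P$ be the set of primes in $[V,2V)$, and let $\mc K$ be a non-empty set of square-free integers in $[Z,2Z)$. Write
\[
P=\#\mc P,\qquad J=\#\mc K,\qquad \mc M=\{kp:k\in\mc K,\ p\in\mc P\}.
\]
Thus $\mc M\subset[M,4M)$ and $\#\mc M=PJ$. Finally, $W\le N$ is an odd square-free number with $\sum_{p\mid W}1/p\le1/4$, and we assume:
\begin{equation}\label{eq:cop}
\begin{gathered}
\text{if $1\le c\le N^2$ and $(c,W)=1$, then all but}\\
\text{$o(JK^{-4})$ members of $\mc K$ are coprime to $c$.}
\end{gathered}
\end{equation}
Two choices of these data will be made in Section \ref{sec5}.

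\section{Small values of a linear form modulo one}\label{sec2}

\begin{lem}\label{lem1}
Let $z\in\mathbb N$, $x\in\mathbb R$ and $U,\Delta>0$. The number of natural numbers $r\le U$ with $\|z\alpha r-x\|\le\Delta$ is
\[
\ll U\Delta+zU/q+q\Delta+1.
\]
\end{lem}

\begin{proof}
By Dirichlet's theorem there is a reduced fraction $a'/q'$ with $q'\le2q$ and $|z\alpha-a'/q'|\le1/(2qq')$. If $a'/q'=za_0/q$, then $q'\ge q/z$. Otherwise
\[
\frac1{qq'}\le\frac z{q^2}+\frac1{2qq'},
\]
so that $q'\ge q/(2z)$. Since $|z\alpha-a'/q'|\le q'^{-2}$, any $q'$ consecutive values of $r$ include $O(q'\Delta+1)$ solutions. The total is therefore $\ll(U/q'+1)(q'\Delta+1)$.
\end{proof}

\begin{lem}\label{lem2}
Let $z\le48M$ be a natural number, $1\le X\le NM$ and $0<\Delta\le5\LL/N$. The number of triples of natural numbers $h\le H$, $d\le D$, $t\le X$ with $\|z\alpha hdt\|\le\Delta$ is
\[
\ll\LL^AHD\,(X\Delta+M^{-1}).
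\]
\end{lem}

\begin{proof}
Put $U=HDX\le N^4$. The count is at most the sum of $\tau(r)^2$ over $r\le U$ with $\|z\alpha r\|\le\Delta$. We use a familiar device for the divisor function (compare \cite{lan}). At most $80/\eta$ prime factors of $r$, counted with multiplicity, exceed $N^{\eta/20}$. The others can be grouped into at most $80/\eta+1$ products, each at most $N^{\eta/10}$. Hence $r$ has a divisor $j\le N^{\eta/10}$ with $\tau(r)^2\ll\tau(j)^A$. Applying Lemma \ref{lem1} with $zj$ and $U/j$ in place of $z$ and $U$, we obtain the bound
\[
\sum_{j\le N^{\eta/10}}\tau(j)^A\Bigl(\frac{U\Delta}j+\frac{zU}q+q\Delta+1\Bigr)
\ll\LL^A\Bigl(U\Delta+N^{\eta/10}\Bigl(\frac{zU}q+q\Delta+1\Bigr)\Bigr).
\]
By \eqref{eq:dio}, each of $zU/q$, $q\Delta$ and $1$ is $\ll HDM^2N^{-\eta}$. The lemma follows, since $M\le N^{\eta/10}$.
\end{proof}

Call a fraction $a/c$ \emph{admissible} for a real number $\beta$ if
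\[
(c,2aW)=1,\qquad C\le c\le YC,\qquad |\beta-a/c|\le2C^{-2}.
\]
To such a fraction we attach the integer $b$ defined by
\begin{equation}\label{eq:b}
4ab\equiv-1\pmod c,\qquad 1\le b\le c.
\end{equation}
Then $(b,c)=1$ and $c\le N^2$. The pair $(b,c)$ determines $a/c$ modulo $1$, and so confines $\beta$ modulo $1$ to an interval of length $4C^{-2}$.

\begin{lem}\label{lem3}
If $\beta$ has no admissible fraction, then $\|t\beta\|\le5\LL/(YC)$ for some natural number $t\le C$.
\end{lem}

\begin{proof}
Let $C_1=YC/(5\LL)\ge C$. Choose a reduced fraction $a'/c'$ with $c'\le C_1$ and $|c'\beta-a'|\le1/C_1$. It is enough to produce an admissible fraction when $c'>C$.

Take $a'',c''$ with $a''c'-a'c''=1$ and $0<c''\le c'$. Consider
\[
a=a''+ja',\qquad c=c''+jc'\qquad(1\le j\le T),
\]
where $T=4\omega(2W)+1\le5\LL-1$. A prime $p\mid2W$ divides $c$ for at most one class of $j$ modulo $p$. This excludes at most $3T/4+\omega(2W)<T$ values of $j$. For any other $j$ we have $(c,2aW)=1$, $C<c\le(T+1)C_1\le YC$, and
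\[
\Bigl|\beta-\frac ac\Bigr|\le\frac1{c'C_1}+\frac1{cc'}\le2C^{-2}.\qedhere
\]
\end{proof}

\section{Quadratic sums}\label{sec3}

Define
\[
\Theta(\beta,\xi)=N^{-1/2}\sum_{n\in\mathbb Z}e^{-\pi n^2/N^2}e(\beta n^2+\xi n).
\]

\begin{lem}\label{lem4}
Uniformly in $\xi$,
\[
|\Theta(\beta,\xi)|^2\ll1+\#\{1\le t\le N\LL:\|2\beta t\|\le\LL/N\}.
\]
\end{lem}

\begin{proof}
Expand the square, writing the two variables as $n+t$ and $n$. We have $n^2+(n+t)^2=2(n+t/2)^2+t^2/2$, so Poisson summation in $n$ gives
\[
|\Theta(\beta,\xi)|^2\ll\sum_{t\in\mathbb Z}\exp\Bigl(-\frac{\pi t^2}{2N^2}-\frac{\pi N^2\|2\beta t\|^2}2\Bigr).
\]
The terms with $|t|>N\LL$ or $\|2\beta t\|>\LL/N$ contribute $O(1)$.
\end{proof}

We next introduce the transformed sums. Let $w=(u,v,\theta,\zeta,\mu,\lambda_1,\lambda_3)$ lie in the box
\begin{equation}\label{eq:box}
M^{1/2}\le u\le YM^{1/2},\qquad |v|\le4,\qquad 0\le\theta,\zeta,\mu,\lambda_1,\lambda_3\le1.
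\end{equation}
For $m\in\mc M$ put $\rho=1-ivm/M$, and for $x\in\mathbb Z$ put
\[
\psi_m(x;w)=\frac{e(\lambda_1m+\lambda_3m^3)}{(u\rho)^{1/2}}
\sum_{l\in\mathbb Z}\exp\Bigl(-\frac{\pi(l-m\theta)^2}{u^2\rho}\Bigr)\,
e\Bigl(\zeta l+\frac{(\mu-x)l^2}m\Bigr),
\]
with the principal square root. This depends on $x$ only modulo $m$. Since $1\le|\rho|^2\le257$, the term with index $l$, including the outer factor, has modulus at most
\begin{equation}\label{eq:term}
u^{-1/2}\exp\Bigl(-\frac{(l-m\theta)^2}{100u^2}\Bigr).
\end{equation}
In particular $\psi_m(x;w)\ll u^{1/2}$.

Fix a grid $\Omega$ in the box \eqref{eq:box}, with mesh $M^{-4}$ in $\lambda_3$ and mesh $M^{-2}$ in the other six coordinates. As $u\le V\le M$, we have
\begin{equation}\label{eq:grid}
\#\Omega\ll M^{17}.
\end{equation}

\begin{lem}\label{lem5}
Let $a/c$ be admissible for $\beta$, and let $b$ be given by \eqref{eq:b}. For any real $\xi,\lambda,\lambda'$ there are $w\in\Omega$ and a complex number $\sigma$ with $|\sigma|=1$ such that
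\[
e(\lambda m+\lambda'm^3)\,\Theta(m\beta,m\xi)=\sigma\leg mc\psi_m(b\bar c;w)+O(M^{-1/2})
\]
for every $m\in\mc M$ coprime to $c$. Here $\leg mc$ is the Jacobi symbol and $c\bar c\equiv1\pmod m$.
\end{lem}

\begin{proof}
Put $u=c/N$ and $v=2N^2M(\beta-a/c)$. These lie in the ranges \eqref{eq:box}, and
\[
N^{1/2}\Theta(m\beta,m\xi)=\sum_ne\Bigl(\frac{man^2}c\Bigr)e^{-\pi\rho n^2/N^2}e(m\xi n).
\]
By Poisson summation in each residue class modulo $c$, the right side equals
\[
\frac N{c\rho^{1/2}}\sum_{j\in\mathbb Z}G(j)\exp\Bigl(-\frac{\pi(j-mc\xi)^2}{u^2\rho}\Bigr),
\qquad G(j)=\sum_{y=1}^ce\Bigl(\frac{may^2+jy}c\Bigr).
\]
The modulus $c$ is odd and coprime to $ma$. Completing the square and using \eqref{eq:b}, we find that
\[
G(j)=\sigma\leg mc c^{1/2}e\Bigl(\frac{b\bar mj^2}c\Bigr),
\]
where $\sigma$ has modulus $1$ and depends only on $a$ and $c$.

Write $c\xi=n_0+\theta$ with $n_0\in\mathbb Z$ and $0\le\theta<1$, and substitute $j=mn_0+l$. Then $j-mc\xi=l-m\theta$. Since $\bar m/c+\bar c/m\equiv1/(mc)\pmod1$,
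\[
\frac{b\bar mj^2}c\equiv\frac{bn_0^2}c\,m+\frac{2bn_0}c\,l+\frac{(b/c-b\bar c)\,l^2}m\pmod1.
\]
Thus the formula of the lemma holds with no error term at the point $w$ of the box given by $u,v,\theta$, by $\mu=b/c$, and by
\[
\zeta\equiv2bn_0/c,\qquad\lambda_1\equiv\lambda+bn_0^2/c,\qquad\lambda_3\equiv\lambda'\pmod1.
\]
This point does not depend on $m$.

It remains to move $w$ to the grid. Write $t=(l-m\theta)/u$, so that $l\ll M(1+|t|)$. Differentiation with respect to $\lambda_3$ multiplies the $l$-th term of $\psi_m$ by $O(M^3)$. Differentiation with respect to any other coordinate multiplies it by $O(M(1+t^2))$. By \eqref{eq:term}, the partial derivatives of $\psi_m$ are $O(M^{7/2})$ and $O(M^{3/2})$ respectively. Moving to a nearest point of $\Omega$ therefore costs $O(M^{-1/2})$.
\end{proof}

\begin{lem}\label{lem6}
Let $w\in\Omega$, $p\in\mc P$ and $k,k'\in\mc K$. Let $x$ run over a complete set of residues modulo $p$ whose members all lie in one class modulo $k$ and in one class modulo $k'$. Then
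\begin{align}
\frac1p\sum_x|\psi_{kp}(x;w)|^2&\ll1,\label{eq:m2}\\
\frac1p\sum_x|\psi_{kp}(x;w)|^4&\ll N^\e Y^2Z,\label{eq:m4}\\
\frac1p\sum_x\psi_{kp}(x;w)\overline{\psi_{k'p}(x;w)}&\ll V^{-1/6}\qquad(k\ne k').\label{eq:mix}
\end{align}
\end{lem}

\begin{proof}
We have $e(-xl^2/(kp))=e(-x\bar kl^2/p)\,e(-x\bar pl^2/k)$, and the last factor is the same for every $x$ considered. Split the range of $l$ into intervals $I_i$ of length $u$, numbered outward from $kp\theta$. By \eqref{eq:term},
\[
\psi_{kp}(x;w)=u^{-1/2}\sum_{i\in\mathbb Z}e^{-|i|}\sum_{l\in I_i}\kappa_l\,e(-x\bar kl^2/p),
\]
with $\kappa_l\ll1$ independent of $x$. The same holds for $k'$. By the triangle inequality and orthogonality, it is enough to count solutions of three congruences with variables in arbitrary intervals $I,I'$ of length $u$. Recall that $u\le p$ and $u^2/p\le Y^2Z$.

The congruence $l_1^2\equiv l_2^2\pmod p$ has $O(u)$ solutions in $I$. This gives \eqref{eq:m2}.

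For \eqref{eq:m4} we count solutions in $I$ of $l_1^2+l_2^2\equiv l_3^2+l_4^2\pmod p$. Write this as
\[
x_1y_1\equiv x_2y_2\pmod p,
\]
where $x_1,y_1=l_1\mp l_3$ and $x_2,y_2=l_4\mp l_2$. For given $x_1,x_2$ the congruence is linear in $y_1,y_2$. On subtracting one fixed solution from the others, we may suppose that all four variables have modulus at most $2u$. Let $r(n)$ count the representations $n=xy$ with $|x|,|y|\le2u$. The number of solutions is then at most
\[
\sum_{n_1\equiv n_2\ (\mathrm{mod}\ p)}r(n_1)r(n_2)\ll\Bigl(1+\frac{u^2}p\Bigr)\sum_nr(n)^2\ll N^\e u^2Y^2Z,
\]
since $r(0)\ll u$ and $r(n)\ll N^\e$ otherwise. This gives \eqref{eq:m4}.

For \eqref{eq:mix} we count $(l,l')\in I\times I'$ with $k'l^2\equiv kl'^2\pmod p$. The set of all integer solutions is a union of at most two lattices. As $k,k'$ are distinct and square-free, $k'l^2-kl'^2$ is a non-zero multiple of $p$ at every non-zero point of either lattice. Such a point has $\max(|l|,|l'|)^2\ge p/(2Z)$. Hence $I\times I'$ contains $O(1+u^2Z/p)=O(Y^2Z^2)$ solutions. Finally, $u^{-1}Y^2Z^2\le V^{-1/2+2/15+1/5}=V^{-1/6}$ by \eqref{eq:par}.
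\end{proof}

\section{Cubic sums}\label{sec4}

Define two functions of period $1$ by
\begin{align*}
B(\beta)&=\sup_{\xi,\lambda,\lambda'}\Bigl|\frac1{PJ}\sum_{m\in\mc M}e(\lambda m+\lambda'm^3)\,\Theta(m\beta,m\xi)\Bigr|,\\
Q(\beta)&=\frac1{PJ}\sum_{m\in\mc M}\sup_\xi|\Theta(m\beta,\xi)|^2.
\end{align*}
Clearly $B(-\beta)=B(\beta)$ and $B(\beta)^2\le Q(\beta)$. Let $\mc E$ be the set of $\beta$ that have an admissible fraction and satisfy
\[
Q(\beta)\le Y,\qquad B(\beta)>1/K.
\]
The next lemma reduces both exponential sum theorems to showing that $\mc E$ is small.

\begin{lem}\label{lem7}
Suppose that $\mc E$ is covered modulo $1$ by $E$ intervals of length $4C^{-2}$, where
\begin{equation}\label{eq:need}
EMK^2\bigl(N^{-1-\eta}+(HN)^{-1}\bigr)\ll N^{-\eta/20}.
\end{equation}
Then
\[
\sum_{h\le H}F(h\alpha)^2\ll\LL^AHN^{3/2}K^{-1}.
\]
\end{lem}

\begin{proof}
We first show that, for any real $\alpha_3$,
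\begin{equation}\label{eq:vdc}
F(\alpha_3)^2\ll\LL^2\Bigl(MN+MN^{1/2}\sum_{1\le d\le D}B(6\alpha_3d)\Bigr).
\end{equation}
After a translation we may take $I\subset[1,N]$ in the definition of $F$. Let $\gamma(n)=\exp(-\pi n^2/(2N^2))$ and $\phi(t)=\sum_{n\in I}\gamma(n)^{-1}e(-nt)$. Partial summation gives $\phi(t)\ll\min(N,\|t\|^{-1})$, and the indicator function of $I$ is $\gamma(n)\int_0^1\phi(t)e(nt)\,dt$. Hence $F(\alpha_3)\ll\LL\sup_{\alpha_1,\alpha_2}|T|$, where
\[
T=\sum_{n\in\mathbb Z}\gamma(n)\,e(\alpha_3n^3+\alpha_2n^2+\alpha_1n).
\]

Fix $m\in\mc M$. Split $T$ into residue classes modulo $2m$ and apply Cauchy's inequality. Two integers in the same class can be written uniquely as $n+md$ and $n-md$. Since $2m<8M$, we obtain
\[
\frac{|T|^2}{8M}\le N^{1/2}\sum_{d\in\mathbb Z}e^{-\pi m^2d^2/N^2}\,e(2\alpha_3d^3m^3+2\alpha_1dm)\,\Theta(6\alpha_3dm,4\alpha_2dm),
\]
the right side being real and non-negative. The terms with $d=0$ or $|d|>D$ contribute $O(N)$. Now average over $m\in\mc M$ before taking absolute values. In view of the identity
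\[
e^{-\pi m^2d^2/N^2}=\int_{-\infty}^\infty e^{-\pi t^2}e(tdm/N)\,dt,
\]
the average of the term with index $d$ has modulus at most $B(6\alpha_3d)$. This proves \eqref{eq:vdc}.

We have $MN\le N^{3/2}/K$ and $MN^{1/2}D=\LL N^{3/2}$. So it is enough to prove that
\begin{equation}\label{eq:sumB}
\sum_{h\le H}\sum_{d\le D}B(6\alpha hd)\ll\LL^AHD/K.
\end{equation}
Lemma \ref{lem4}, together with Lemma \ref{lem2} for $z=12m$, $X=N\LL$ and $\Delta=\LL/N$, gives
\begin{equation}\label{eq:sumQ}
\sum_{h\le H}\sum_{d\le D}Q(6\alpha hd)\ll\LL^AHD.
\end{equation}
If $\beta=6\alpha hd$ has $B(\beta)>1/K$, then one of three things happens.
\begin{enumerate}
\item[(a)] $Q(\beta)>Y$. By \eqref{eq:sumQ} this holds for $O(\LL^AHD/Y)$ pairs $(h,d)$.
\item[(b)] $\beta$ has no admissible fraction. By Lemma \ref{lem3}, and Lemma \ref{lem2} with $z=6$, $X=C$ and $\Delta=5\LL/(YC)$, this holds for $O(\LL^AHD/Y)$ pairs.
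\item[(c)] $\beta\in\mc E$. By Lemma \ref{lem1} and \eqref{eq:dio}, the number of $r\le HD$ for which $6\alpha r$ lies modulo $1$ in a given interval of length $4C^{-2}$ is
\[
\ll\frac{HD}{N^2}+\frac{HD}q+\frac q{N^2}+1\ll HDM\bigl(N^{-1-\eta}+(HN)^{-1}\bigr).
\]
Each $r$ has $O(N^\e)$ factorizations $hd$. By \eqref{eq:need}, case (c) holds for $O(HD/Y)$ pairs.
\end{enumerate}
By Cauchy's inequality and \eqref{eq:sumQ}, these pairs contribute $O(\LL^AHDY^{-1/2})$ to \eqref{eq:sumB}. The remaining pairs contribute at most $HD/K$. Since $Y=K^2$, the lemma follows.
\end{proof}

\begin{lem}\label{lem8}
Let $\beta\in\mc E$, let $a/c$ be admissible for $\beta$, and let $b$ be given by \eqref{eq:b}. There is a point $w\in\Omega$ such that
\begin{gather}
\sum_{p\nmid bc}\Bigl|\sum_{(k,c)=1}\leg kc\psi_{kp}(b\bar c;w)\Bigr|\ge\frac{PJ}{2K},\label{eq:bias}\\
\sum_{p\nmid bc}\ \sum_{(k,c)=1}|\psi_{kp}(b\bar c;w)|^2\le3YPJ.\label{eq:size}
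\end{gather}
Here and below, $p$ runs over $\mc P$ and $k$ over $\mc K$.
\end{lem}

\begin{proof}
Choose $\xi,\lambda,\lambda'$ for which the average defining $B(\beta)$ exceeds $1/K$ in modulus. Discard those $m=kp$ with $p\mid bc$ or $(k,c)>1$. Only $O(1)$ primes of $\mc P$ divide $bc$, so by \eqref{eq:par} and \eqref{eq:cop} we discard $o(PJK^{-4})$ terms. Since $Q(\beta)\le K^2$, Cauchy's inequality shows that they contribute $o(PJ/K)$ to the sum over $m$.

Apply Lemma \ref{lem5} to the remaining terms. The error $O(M^{-1/2})$ is $o(1/K)$, and \eqref{eq:bias} follows. The same approximation and the bound $Q(\beta)\le Y$ give \eqref{eq:size}.
\end{proof}

\section{Application of the large sieve and the larger sieve}\label{sec5}

We need the additive form of Young's large sieve for rationals.

\begin{lem}\label{lem9}
Let $R,X\ge1$. For any complex numbers $\gamma(r,t)$,
\[
\sum_{\substack{bc\le X\\(b,c)=1}}\Biggl|\sum_{\substack{r\le R\\(r,bc)=1}}\ \sum_{\substack{t\bmod r\\(t,r)=1}}\gamma(r,t)\,e\Bigl(\frac{tb\bar c}r\Bigr)\Biggr|^2
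\ll(R^2+X)^{1+\e}\sum_{r,t}|\gamma(r,t)|^2,
\]
where $b,c,r$ are natural numbers.
\end{lem}

\begin{proof}
This is the dual of \cite[Theorem 1.2]{young}, summed over dyadic ranges of $r$ and $bc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take
\[
s=\lceil40/\eta\rceil,\qquad V=N^{1/s},\qquad K=N^{\eta^2/1200},\qquad Z=K^5,\qquad W=1,
\]
and let $\mc K$ be the set of primes in $[Z,2Z)$. Then $N^{\eta/41}\le V\le N^{\eta/40}$ and $K^{100}\le V$, so \eqref{eq:par} holds. Also $J\gg K^5/\LL$, while an integer $c\le N^2$ has $O(1)$ prime factors in $\mc K$. This gives \eqref{eq:cop}. By Lemma \ref{lem7}, it suffices to verify \eqref{eq:need}.

For each $\beta\in\mc E$ choose $b,c,w$ as in Lemma \ref{lem8}. Our first step removes the Jacobi symbol. By \eqref{eq:bias} and Cauchy's inequality,
\[
\sum_{p\nmid bc}\Bigl|\sum_{k\nmid c}\leg kc\psi_{kp}(b\bar c;w)\Bigr|^2\ge\frac{PJ^2}{4K^2}.
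\]
By \eqref{eq:size}, the diagonal terms contribute at most $3K^2PJ\le PJ^2/(8K^2)$. So there are distinct $k,k'\in\mc K$, both coprime to $c$, with
\begin{equation}\label{eq:pair}
\Bigl|\sum_{p\nmid bc}\psi_{kp}(b\bar c;w)\overline{\psi_{k'p}(b\bar c;w)}\Bigr|\ge\frac P{8K^2}.
\end{equation}
Sort the numbers $\beta\in\mc E$ into classes according to $w$, $k$, $k'$ and the residue of $b\bar c$ modulo $kk'$. By \eqref{eq:grid} there are $O(M^{17}Z^4)$ classes. Fix one, and let $\mc R$ be the set of pairs $(b,c)$ that arise from it.

With the residue modulo $kk'$ fixed, $\psi_{kp}(x;w)\overline{\psi_{k'p}(x;w)}$ is a function of $x$ modulo $p$. Subtract its mean value, and call the result $\Psi_p(x)$. The functions $\Psi_p$ are the same for all members of $\mc R$. By \eqref{eq:mix} the mean subtracted is $O(V^{-1/6})=o(K^{-2})$. By \eqref{eq:m4} and Cauchy's inequality,
\begin{equation}\label{eq:Psi}
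\sum_{x\bmod p}\Psi_p(x)=0,\qquad\frac1p\sum_{x\bmod p}|\Psi_p(x)|^2\ll N^\e Y^2Z=N^\e K^9.
\end{equation}

Let $(b,c)\in\mc R$, and put $z_p=\Psi_p(b\bar c)$ for $p\nmid bc$. From \eqref{eq:pair},
\[
\Bigl|\sum_pz_p\Bigr|\ge\frac P{9K^2}.
\]
We have $z_p\ll u\le YM^{1/2}$, and \eqref{eq:size} gives $\sum_p|z_p|\ll YZP$. Therefore
\[
\sum_p|z_p|^2\ll Y^2ZM^{1/2}P\le V^{4/5}P=o(P^2K^{-4}).
\]
It follows that $\sum_pz_p^j=o(|\sum_pz_p|^j)$ for $2\le j\le s$. By Newton's identities, the $s$-th elementary symmetric function of the $z_p$ is $(1+o(1))(\sum_pz_p)^s/s!$. Thus, if $\mc S$ denotes the set of products of $s$ distinct primes of $\mc P$,
\begin{equation}\label{eq:sym}
\Biggl|\sum_{\substack{r\in\mc S\\(r,bc)=1}}\ \prod_{p\mid r}\Psi_p(b\bar c)\Biggr|\gg\Bigl(\frac P{K^2}\Bigr)^s\qquad((b,c)\in\mc R).
\end{equation}

By \eqref{eq:Psi}, the Chinese remainder theorem and Parseval's identity, for $r\in\mc S$ we have
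\[
\prod_{p\mid r}\Psi_p(x)=\sum_{\substack{t\bmod r\\(t,r)=1}}\gamma(r,t)\,e\Bigl(\frac{tx}r\Bigr),\qquad
\sum_t|\gamma(r,t)|^2\ll N^\e K^{9s}.
\]
The set $\mc S$ has at most $P^s$ members, each at most $2^sN$. Also $bc\le Y^2C^2=K^4MN^2$. Lemma \ref{lem9} and \eqref{eq:sym} now yield
\[
\#\mc R\,\Bigl(\frac P{K^2}\Bigr)^{2s}\ll N^{2+\e}MK^{4+9s}P^s.
\]
Since $P^s\gg N\LL^{-s}$, we conclude that $\#\mc R\ll N^{1+\e}MK^{4+13s}$.

Each pair $(b,c)$ confines $\beta$ to one interval of length $4C^{-2}$. Summing over the classes, we may take
\[
E\ll N^{1+\e}M^{18}K^{24+13s}.
\]
As $H\ge N^\eta$ and $M=K^5N^{1/s}$, the left side of \eqref{eq:need} is
\[
\ll N^{-\eta+19/s+\e}K^{121+13s}.
\]
Now $19/s\le0.475\eta$, and
\[
(121+13s)\frac{\eta^2}{1200}\le\frac{(520+134\eta)\eta}{1200}<0.462\eta.
\]
Hence \eqref{eq:need} holds, and Theorem \ref{thm2} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
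Take $V=N^{\eta/20}$ and $y=\eta\LL/400$, and let $W$ be the product of the primes in $(y,2y]$. By the prime number theorem,
\[
W\le V^{1/10},\qquad\omega(W)\sim\frac{\eta\LL}{400\log\LL},
\]
and the sum of the reciprocals of these primes is $o(1)$. Choose a power of two $Z\le W$ for which $[Z,2Z)$ contains as many divisors of $W$ as possible, and let $\mc K$ be the set of those divisors. Then
\begin{equation}\label{eq:J}
2^{\omega(W)}\LL^{-1}\le J\le W.
\end{equation}
Put $K=J^{1/3}$. Condition \eqref{eq:par} holds. So does \eqref{eq:cop}, with no exceptional $k$.

For each $\beta\in\mc E$ choose $b,c,w$ as in Lemma \ref{lem8}. Sort the $\beta$ according to $w$, the residue of $b\bar c$ modulo $W$, and the function $\chi(k)=\leg kc$ on the divisors of $W$. There are $O(M^{17}W^2)$ classes. Fix one, let $\mc R$ be the corresponding set of pairs $(b,c)$, and put $R=\#\mc R$.

With the residue modulo $W$ fixed,
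\[
\Phi_p(x)=\sum_{k\in\mc K}\chi(k)\psi_{kp}(x;w)
\]
is a function of $x$ modulo $p$. By \eqref{eq:m2} and \eqref{eq:mix},
\[
\frac1p\sum_{x\bmod p}|\Phi_p(x)|^2\ll J+J^2V^{-1/6}\ll J.
\]
Let $n_p(x)$ be the number of $(b,c)\in\mc R$ with $p\nmid bc$ and $b\bar c\equiv x\pmod p$. Summing \eqref{eq:bias} over $\mc R$ and applying Cauchy's inequality, we obtain
\[
\Bigl(\frac{RPJ}{2K}\Bigr)^2\le\Bigl(\sum_p\sum_{x\bmod p}n_p(x)|\Phi_p(x)|\Bigr)^2\ll PVJ\sum_p\sum_{x\bmod p}n_p(x)^2.
\]

We bound the last sum as in the larger sieve. Distinct pairs $(b,c)$, $(b',c')$ in $\mc R$ represent distinct rationals, so $0<|bc'-b'c|\le N^4$. This integer has $O(1)$ prime factors in $\mc P$. Hence
\[
\sum_p\sum_xn_p(x)^2\ll RP+R^2.
\]
Since $J=K^3$, it follows that $RPK\ll VP+VR$. But $PK/V\gg K/\LL\to\infty$, so the term $VR$ can be absorbed on the left, and $R\ll V$.

We may therefore take $E\ll M^{17}W^2V\le M^{19}$. As $M\le N^{1/40}$, the left side of \eqref{eq:need} is $\ll M^{21}/N\le N^{-19/40}$. Lemma \ref{lem7} gives
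\[
F(\alpha)\ll\LL^AN^{3/4}J^{-1/6}.
\]
The theorem follows from \eqref{eq:J}, because $(\log2)/2400>1/4000$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We use \cite[Theorem 2.2]{rcb2}: if $H$ is a natural number and $\|x_n\|\ge1/H$ for $n=1,\dots,N$, then
\begin{equation}\label{eq:mont}
\sum_{h\le H}\Bigl|\sum_{n\le N}e(hx_n)\Bigr|>\frac N6.
\end{equation}
Take $\eta=1/4$ and $H=\lceil(2N)^\nu\rceil$. Whenever \eqref{eq:dio} holds, Theorem \ref{thm2} and Cauchy's inequality give
\begin{equation}\label{eq:fin}
\sum_{h\le H}F(h\alpha)\ll HN^{3/4-1/38400+\e}=o(N).
\end{equation}

For part (ii), let $\alpha$ be the leading coefficient of $f$. Let $a_0/q$ be a convergent to $\alpha$ with $q$ large, and put $N=\lfloor q^{2/3}\rfloor$. Then \eqref{eq:dio} holds. By \eqref{eq:fin}, the inequality \eqref{eq:mont} fails for $x_n=f(N+n)$. So some $n\in(N,2N]$ has $\|f(n)\|<1/H\le n^{-\nu}$. Letting $q\to\infty$ gives infinitely many solutions.

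For part (i), let $N$ be large and suppose that $\|\alpha n^3\|\ge1/H$ for all $n\le N$. Then \eqref{eq:mont} holds with $x_n=\alpha n^3$. By Dirichlet's theorem we may write $\alpha=a_0/q+\theta$, with
\[
(a_0,q)=1,\qquad q\le HN^{7/4},\qquad q|\theta|\le H^{-1}N^{-7/4}.
\]
If $q\ge N^{5/4}$, then \eqref{eq:dio} holds and \eqref{eq:fin} contradicts \eqref{eq:mont}. Hence $q<N^{5/4}$.

Put $q_h=q/(q,h)$. The standard major arc estimates \cite[Theorems 4.1, 4.2 and Lemma 2.8]{vau2} give
\[
\sum_{n\le N}e(h\alpha n^3)\ll\frac N{q_h^{1/3}(1+hN^3|\theta|)^{1/3}}+q_h^{1/2+\e}(1+hN^3|\theta|)^{1/2}.
\]
For $h\le H$ the second term is $O(N^{5/8+\e})$, so it contributes $o(N)$ to \eqref{eq:mont}. For the first term we use
\[
1+hN^3|\theta|\ge\frac hH\,(1+HN^3|\theta|),\qquad\sum_{h\le H}\frac{(q,h)^{1/3}}{h^{1/3}}\ll\tau(q)H^{2/3}.
\]
Thus \eqref{eq:mont} implies
\[
q(1+HN^3|\theta|)\ll H^3N^\e.
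\]
Since $\nu<1/3$, it follows that $q\le N$ and
\[
\|\alpha q^3\|\le q^3|\theta|\ll H^8N^{\e-3}=o(1/H).
\]
This contradicts our supposition and completes the proof of Theorem \ref{thm1}.
\end{proof}

\end{document}
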